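# Disclination Lines and Sharp Uniform Estimates for a Subquadratic Landau–de Gennes Energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider minimizers of a Landau–de Gennes energy whose elastic term grows like $|\nabla Q|^p$, $1<p<2$, as the elastic constant tends to zero. In three dimensions, we show that the singular set of the limit is a locally finite graph of locally finite length, with vertices of even degree. Under a mild further condition on the elastic term, its edges are $C^{1,\gamma}$ curves, along which the tangent map is a unique defect of strength $1/2$. We also prove that the minimizers converge across the defects in $W^{1,q}_{\rm loc}$ for every $q<2$, and we find the exact order of their bulk energy and of their maximal gradient.

## 1 Introduction

Nematic liquid crystals display both point defects and line defects, or disclinations. For a quadratic elastic energy, Landau–de Gennes minimizers of bounded energy converge to a minimizing harmonic map as the elastic constant vanishes [14, 18], and this map has point defects only. Ball & Bedford [2] proposed subquadratic elastic energies, for which disclinations have finite cost.

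The corresponding Landau–de Gennes problem was analysed by Canevari, Majumdar & Stroffolini [5]. Their main theorem gives $C^1$ convergence of minimizers outside a closed set $S$ with $\mathcal H^{d-p}(S)=0$, where $d\in\{2,3\}$ is the dimension. It does not describe $S$, and gives no sharp estimates near it.

More is known about the limit problem. For $p$-minimizing harmonic maps in three dimensions, $S$ has dimension at most one [11, 13]. Following Naber, Valtorta & Veronelli [17], Vedovato [20] proved that it is rectifiable, with locally finite Minkowski content. The closest result to ours is due to Canevari & Orlandi [6]. For the target $\mathbb{RP}^2$, they split $S$ into a closed set of Hausdorff dimension one and a set that is locally finite away from the first. These results leave open whether the first set consists of curves, and whether point defects can accumulate on it.

We answer both questions. The set $S$ is a locally finite graph, and for a class of energies that includes the model examples of [5, 6] its edges are $C^{1,\gamma}$. To our knowledge, this is new even for $p$-harmonic maps. We also obtain optimal estimates across the defects, uniformly in the elastic constant, including the endpoint weak-$L^2$ bound for the gradient. For quadratic energies, uniform $W^{1,q}$ and bulk estimates were proved by Fu, Wang & Wang [9] and Canevari, Fu & Wang [4]. In that setting the lines carry a diverging energy and are straight in the limit.

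The proof draws on several earlier ideas. The use of topology and of Reifenberg's theorem to produce singular curves goes back to Hardt & Lin [12]; see also [1, 15]. The volume bound follows the method of Naber & Valtorta [16], and the decay estimate is modelled on Simon's analysis of cylindrical singularities [19]. The main new difficulty is that the linearized equation away from a disclination places no constraint on the displacement of the line. We recover the missing constraint from inner variations, as a Neumann condition for an equation of Caffarelli–Silvestre type [3]. A topological lower bound then controls the energy near the line.

All our results are interior. We do not classify the vertices of the graph, nor decide whether junctions actually occur.

## 2 The model and the main result

Let $\Omega\subset\mathbb R^d$, $d\in\{2,3\}$, be a bounded smooth domain, and let $S_0$ be the space of traceless symmetric $3\times3$ matrices. The bulk potential is
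$$f_B(Q)=A_0-\tfrac{A_2}{2}\operatorname{tr}Q^2-\tfrac{A_3}{3}\operatorname{tr}Q^3+\tfrac{A_4}{4}(\operatorname{tr}Q^2)^2,\qquad A_2,A_3,A_4>0,$$
with $A_0$ chosen so that $\min f_B=0$. For a suitable $s_+>0$, its zero set is
$$\mathcal N=\{s_+(n\otimes n-I/3):n\in\mathbb S^2\}\simeq\mathbb{RP}^2 .$$
We call $n$ the director. Let $Q_L$ minimize
$$\int_\Omega \phi(|\nabla Q|)+\frac1L f_B(Q)$$
among maps that agree on $\partial\Omega$ with a given $\mathcal N$-valued map $Q_b$ of finite energy. The assumptions of [5] are:

- **(H1)** $\phi\in C^1[0,\infty)\cap C^2(0,\infty)$.
- **(H2)** $\phi(0)=\phi'(0)=0$ and $\phi''>0$ on $(0,\infty)$.
- **(H3)** $c_0\phi'(t)\le t\phi''(t)\le c_1\phi'(t)$, with $c_0>0$.
- **(H4)** $M:=\sup_t\,(t\phi'(t)-p\phi(t))<\infty$ for some $p\in(1,2)$.
- **(H5)** $|\phi''(t+h)-\phi''(t)|\le c\,\phi''(t)(|h|/t)^{\beta}$ for $|h|<t/2$, with $\beta>0$.

By (H4), $t^{-p}(\phi(t)+M/p)$ is non-increasing. We require $p$ to be the actual growth exponent:
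$$\ell:=\lim_{t\to\infty}t^{-p}\phi(t)>0.\tag{1}$$
This condition is implicit in [5], whose main theorem fails without it (Remark 1). In one statement we also use

- **(H6)** $|t\phi'(t)-p\phi(t)|\le C(1+t)^{p-\sigma}$ for some $\sigma\in(0,1]$.

All these conditions hold for $\phi(t)=(t^2+k)^{p/2}-k^{p/2}$, $k\ge0$.

We take the following facts from [5, §§3.1–3.2]. Minimizers exist, belong to $C^{1,\alpha}_{\rm loc}$, and satisfy $|Q_L|\le\sqrt{2/3}\,s_+$. Along a sequence $L_k\to0$, they converge weakly to a map $Q_0$ that minimizes $\int\phi(|\nabla Q|)$ among $\mathcal N$-valued maps, and the energies converge on every smooth $\omega\Subset\Omega$. We fix such a sequence and set
$$S=\Big\{x\in\Omega:\liminf_{\rho\to0}\rho^{p-d}\int_{B_\rho(x)}\phi(|\nabla Q_0|)>0\Big\}.$$

**Definition 1.** In cylindrical coordinates $(r,\theta,z)$, or polar coordinates if $d=2$, let $V_0$ be the map with director $(\cos\frac\theta2,\sin\frac\theta2,0)$. A *half-vortex* is a map obtained from $V_0$ by orthogonal transformations of the domain and of the director. A point $x\in S$ is a *disclination point* if every $L^1_{\rm loc}$ limit of $Q_0(x+\rho\,\cdot)$ along a sequence $\rho\to0$ is a half-vortex. The other points of $S$ form the set $\Sigma$.

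**Theorem 1.** *Assume (H1)–(H5) and (1). Then $S$ is relatively closed, $Q_0\in C^{1,\alpha}_{\rm loc}(\Omega\setminus S)$, and $Q_{L_k}\to Q_0$ in $C^1_{\rm loc}(\Omega\setminus S)$. Moreover, the following hold for every compact $K\subset\Omega$, with $C_K$ independent of $L$ and $Q_b$.*

*(i) We have $|\{x\in K:\operatorname{dist}(x,S)<\rho\}|\le C_K\rho^2$, so $\mathcal H^{d-2}(S\cap K)<\infty$. If $d=2$, then $\Sigma=\emptyset$. If $d=3$, then $\Sigma\cap K$ is finite and $S\setminus\Sigma$ is a one-dimensional topological manifold. Each point of $\Sigma$ has a neighbourhood in $S$ made of that point and an even number (possibly zero) of otherwise disjoint arcs issuing from it.*

*(ii) The function $\operatorname{dist}(\cdot,S)\,|\nabla Q_0|$ is bounded near each point of $S$, and tends to $s_+/\sqrt2$ at each disclination point.*

*(iii) If (H6) holds, there is $\gamma>0$ such that $S\setminus\Sigma$ is an embedded $C^{1,\gamma}$ curve when $d=3$. In both dimensions, at each disclination point $x$ there is a half-vortex $V$ with $\|Q_0(x+\rho\,\cdot)-V\|_{L^1(B_1)}=O(\rho^\gamma)$.*

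*(iv) For all small $L$ and all $\lambda>0$,*
$$|\{x\in K:|\nabla Q_L|>\lambda\}|\le \frac{C_K}{\lambda^{2}},\qquad \sup_K|\nabla Q_L|\le C_KL^{-1/p},\qquad \frac1L\int_Kf_B(Q_L)\le C_KL^{2/p-1}.$$
*In particular, $Q_{L_k}\to Q_0$ strongly in $W^{1,q}_{\rm loc}(\Omega)$ for every $q<2$.*

*(v) If the interior of $K$ contains a disclination point, then $\nabla Q_0\notin L^2(K)$, and the last two bounds in (iv) are matched by lower bounds of the same order along $L_k$.*

The proof shows that (i)–(iii) also hold for every $p$-minimizing harmonic map into $\mathcal N$.

### 2.1 Notation and scaling

If $d=2$, we regard all maps as functions of three variables that do not depend on the third. They remain locally minimizing by Fubini's theorem, so we take $d=3$ from now on.

We divide the norm of $S_0$ by $\sqrt2s_+$, so that $|\nabla Q|=|\nabla n|$ for $\mathcal N$-valued maps. After multiplying the functional by a constant and renaming $\phi$ and $L$, we may assume $\ell=1$.

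Let $\Pi$ be the nearest-point projection onto $\mathcal N$. The minimum of $f_B$ is non-degenerate [5, §3.4]. Thus, on bounded sets, $f_B\sim\operatorname{dist}^2(\cdot,\mathcal N)$ and $|Df_B|\le C\operatorname{dist}(\cdot,\mathcal N)$. Near $\mathcal N$ we also have $Df_B(Q)\cdot(Q-\Pi Q)\ge c|Q-\Pi Q|^2$.

Put $\phi_s(t)=s^p(\phi(t/s)+M/p)$ for $0<s\le1$, and $\phi_0(t)=t^p$. Then
$$t^p\le\phi_s(t)\le C(1+t^p),\qquad t\phi_s'(t)\le p\phi_s(t),\qquad \phi_s(\lambda t)\le(1+\lambda^p)\phi_s(t).\tag{2}$$
Moreover, $\sup_t|\phi_s(t)-t^p|/(1+t^p)\to0$ as $s\to0$. The functions $\phi_s-\phi_s(0)$ satisfy (H1)–(H3) and (H5) uniformly in $s$, and $\phi_s'(1)\sim1$.

**Definition 2.** An *$(s,\varepsilon)$-minimizer* is, up to rotations of the domain and of the director, one of the following:

- a map $Q_L(x+s\,\cdot)$, with $0<s\le1$ and $\varepsilon=L^{1/p}/s$;
- a map $Q_0(x+s\,\cdot)$, with $0<s\le 1$ and $\varepsilon=0$;
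- any locally $p$-minimizing harmonic map into $\mathcal N$, with $s=\varepsilon=0$.

Such a map $u$ locally minimizes the integral of $e(u)=\phi_s(|\nabla u|)+\varepsilon^{-p}f_B(u)$. If $\varepsilon=0$, the last term is omitted and competitors are $\mathcal N$-valued. A minimizer on a ball is understood to be defined near its closure. We write
$$u_{x,\rho}=u(x+\rho\,\cdot),\qquad \Theta_u(x,\rho)=\rho^{p-3}\int_{B_\rho(x)}e(u),\qquad a_u=\frac{\phi_s'(|\nabla u|)}{|\nabla u|},$$
with $a_u\nabla u=0$ where $\nabla u=0$. If $s\rho\le1$, then $u_{x,\rho}$ is an $(s\rho,\varepsilon/\rho)$-minimizer and $\Theta_{u_{x,\rho}}(0,t)=\Theta_u(x,\rho t)$.

## 3 Uniform estimates for minimizers

### 3.1 Preliminaries

Inner variations give, as in [5, §3.1],
$$\int T_u:\nabla X=0,\qquad (T_u)_{ij}=e(u)\delta_{ij}-a_u\,\partial_iu\cdot\partial_ju,\tag{3}$$
for smooth compactly supported fields $X$. Taking $X$ radial and using $t\phi_s'\le p\phi_s$, we obtain
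$$\Theta_u(x,R)-\Theta_u(x,\rho)\ge\int_{B_R(x)\setminus B_\rho(x)}a_u\,\frac{|(y-x)\cdot\nabla u|^2}{|y-x|^{5-p}}\,dy .\tag{4}$$
Hence the density $\Theta_u(x)=\lim_{\rho\to0}\Theta_u(x,\rho)$ exists and is upper semicontinuous.

**Lemma 1.** *(a) If $u$ is an $(s,\varepsilon)$-minimizer on $B_{2\rho}(x)$ and $s\rho\le1$, then $\Theta_u(x,\rho)\le C\rho^p\phi_s(1/\rho)\le C'$.*

*(b) Let $u_k$ be $(s_k,\varepsilon_k)$-minimizers on a fixed ball, or on balls exhausting $\mathbb R^3$, with $s_k,\varepsilon_k\to0$. Then a subsequence converges in $W^{1,p}_{\rm loc}$ to a $(0,0)$-minimizer $U$, and $e(u_k)\rightharpoonup|\nabla U|^p$ as measures.*

*Proof.* We use the projection method of Hardt, Kinderlehrer and Lin [10, 11]. Let $\lambda_1\ge\lambda_2\ge\lambda_3$ be the eigenvalues of $Q$. The director of $\Pi(Q)$ is the leading eigenvector, so $\Pi$ is smooth where $\lambda_1>\lambda_2$, with $|D\Pi|\le C/(\lambda_1-\lambda_2)$. In terms of eigenvalues, Lebesgue measure on $S_0$ has density proportional to $\prod_{i<j}|\lambda_i-\lambda_j|$. As $p<2$, it follows that $\Pi\in W^{1,p}_{\rm loc}(S_0)$.

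For $Y$ in a small ball of $S_0$, put $\Pi_Y=(\Pi(\cdot-Y)|_{\mathcal N})^{-1}\circ\Pi(\cdot-Y)$. This map is $\mathcal N$-valued and satisfies $|Q-\Pi_YQ|\le C\operatorname{dist}(Q,\mathcal N)$. Also, $\int|D\Pi_Y(Q)|^p\,dY\le C$ for bounded $Q$.

Let $v\in W^{1,p}(B_R;\mathcal N)$, and let $\chi\in C_c^\infty(B_R)$ be a cut-off equal to $1$ on $B_t$. For a.e. $Y$, the map
$$w=\Pi_Y(\chi v+(1-\chi)u)+(1-\chi)(u-\Pi_Yu)$$
is a competitor for $u$. It equals $v$ on $B_t$, and $f_B(w)\le Cf_B(u)$. We average over $Y$, using (2) and $\operatorname{dist}(u,\mathcal N)\le|u-v|$, and find
$$\int_{B_R}e(u)\le\int_{B_t}\phi_s(|\nabla v|)+C\int_{B_R\setminus B_t}\Big[e(u)+\phi_s(|\nabla v|)+\phi_s\Big(\frac{|u-v|}{R-t}\Big)\Big].\tag{5}$$

For (a), take $v$ constant and $\rho\le t<R\le2\rho$. Filling the hole gives, with some $\vartheta<1$,
$$\int_{B_t}e(u)\le\vartheta\int_{B_R}e(u)+C\rho^{3+p}\phi_s(1/\rho)(R-t)^{-p}.$$
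The usual iteration over radii proves (a).

For (b), part (a) gives a subsequence with $u_k\rightharpoonup U$ in $W^{1,p}_{\rm loc}$ and $e(u_k)\rightharpoonup\mu\ge|\nabla U|^p$. The map $U$ is $\mathcal N$-valued. Suppose that $\mu(\partial B_t)=0$ and $v=U$ outside $B_t$. Letting $k\to\infty$ and then $R\downarrow t$ in (5), we get $\mu(B_t)\le\int_{B_t}|\nabla v|^p$. So $U$ is minimizing. The choice $v=U$ gives $\mu=|\nabla U|^p$, and hence strong convergence. ∎

*Remark 1.* The first inequality in (a) does not use (1). It gives $\rho^{p-d}\int_{B_\rho}\phi(|\nabla Q_0|)\le C\rho^p(\phi(1/\rho)+M)$, so $S$ is always empty when $\ell=0$.

For example, $\phi(t)=t^q$ with $1<q<p$ satisfies (H1)–(H5). Take $Q_b=V_0$ on the unit disc. Then $Q_0$ is continuous near the boundary [11, §5] and its boundary loop is not contractible, so it has an interior discontinuity although $S=\emptyset$. Thus (1) cannot be omitted from Theorem 1, or from the main theorem of [5].

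### 3.2 A small-energy estimate

The next result is essentially contained in [5, §§3.4–3.5]. We include a short proof along similar lines, because we need constants independent of $s$.

**Proposition 1.** *There are $\kappa,\alpha,c_*,C>0$ such that every $(s,\varepsilon)$-minimizer $u$ on $B_1$ has the following properties.*

*(a) If $\Theta_u(0,1)<\kappa$, then*
$$\sup_{B_{1/8}}e(u)+\|u\|_{C^{1,\alpha}(B_{1/8})}\le C,\qquad\|\operatorname{dist}(u,\mathcal N)\|_{L^6(B_{1/8})}\le C\varepsilon^p .$$

*(b) If $0<\varepsilon\le1$, then $\Theta_u(0,c_*\varepsilon)<\kappa$.*

*Proof.* For $(0,0)$-minimizers, (a) is the regularity theorem of [11]; see also [17]. For rescalings of $Q_0$, it follows from the case $\varepsilon>0$ by convergence of the energies. So let $\varepsilon>0$. Then $\operatorname{div}(a_u\nabla u)=g:=\varepsilon^{-p}Df_B(u)$.

Put $F_u=a_u^{1/2}\nabla u$, and let $\Phi(u,\rho)$ be the mean square oscillation of $F_u$ on a ball $B_\rho$. Let $w$ minimize $\int_{B_R}\phi_s(|\nabla w|)$ among $S_0$-valued maps equal to $u$ on $\partial B_R$. It takes values in the convex hull of $u(\partial B_R)$. By [8], for some $\alpha_0>0$,
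$$\sup_{B_{R/2}}|F_w|^2\le CR^{-3}\int_{B_R}|F_w|^2,\qquad\Phi(w,\rho)\le C(\rho/R)^{\alpha_0}\Phi(w,R).\tag{6}$$
Testing the two equations with $u-w$ gives
$$\int_{B_R}|F_u-F_w|^2\le C\operatorname*{osc}_{B_R}u\int_{B_R}|g| .\tag{7}$$

*Step 1.* Suppose that $e(u)\le 8^p$ on $B_1$. We claim that $\|\operatorname{dist}(u,\mathcal N)\|_{L^6(B_{3/4})}\le C\varepsilon^p$. This is trivial unless $\varepsilon$ is small. In that case $u$ is close to $\mathcal N$, and $\nu=u-\Pi u$ satisfies
$$\nabla u:\nabla\nu\ge-C|\nu||\nabla u|^2,\qquad 2\,\partial_ju\cdot\nu=\partial_j|\nu|^2 .$$
Testing the equation with $\chi^6|\nu|^4\nu$, where $\chi$ is a cut-off, yields $\varepsilon^{-p}\int|\chi\nu|^6\le C\int|\chi\nu|^5$. The claim follows by Hölder's inequality.

Thus $g$ is bounded in $L^6(B_{3/4})$, and $\varepsilon^{-p}f_B(u)$ is bounded in $W^{1,6}(B_{3/4})$. On balls contained in $B_{3/4}$, (6) and (7) give
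$$\Phi(u,\rho)\le C(\rho/R)^{\alpha_0}\Phi(u,R)+C(R/\rho)^3R^{1/2}.$$
Campanato's iteration bounds a Hölder norm of $F_u$. Hence $\nabla u$ and $e(u)$ are bounded in $C^\alpha(B_{1/2})$.

*Step 2.* Assume $\Theta_u(0,1)<\kappa$. Let $x_0$ maximize $(\frac12-|x|)^pe(u)(x)$ on $\overline B_{1/2}$, and put $\rho=e(u)(x_0)^{-1/p}$. If $2\rho\le\frac12-|x_0|$, the energy density of $u_{x_0,\rho}$ is at most $2^p$ on $B_1$ and equals $1$ at the origin. Step 1 then gives
$$c\le\Theta_u(x_0,\rho)\le\Theta_u(x_0,\tfrac12)\le4\kappa,$$
which is false for small $\kappa$. Therefore $e(u)\le8^p$ on $B_{1/4}$, and Step 1 applied to $u_{0,1/4}$ proves (a).

*Step 3.* For $\tau<1/2$, the map $u_{0,\tau\varepsilon}$ solves the equation with $|g|\le C\tau^p$. By (6), (7) and Lemma 1(a),
$$\Theta_u(0,\rho\tau\varepsilon)\le C\rho^p+C\tau^p\rho^{p-3}\qquad\text{for }\rho<1/2 .$$
Choosing first $\rho$ and then $\tau$ small proves (b). ∎

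We define
$$Z_\rho(u)=\{x:\Theta_u(x,\rho)\ge\kappa\},\qquad\operatorname{sing}u=\{x:\Theta_u(x)\ge\kappa\}.$$
By Proposition 1, $\operatorname{sing}u=\{\Theta_u>0\}$, so $S=\operatorname{sing}Q_0$. The first assertion of Theorem 1 follows by the Arzelà–Ascoli theorem.

In the same way, the convergence in Lemma 1(b) is $C^1_{\rm loc}$ outside $\operatorname{sing}U$. Moreover, limits of points $x_k\in Z_{\rho_k}(u_k)$ with $\rho_k\to0$ belong to $\operatorname{sing}U$.

### 3.3 Minimizers close to a half-vortex

If $\varepsilon=0$, a *tangent map* of $u$ at $x$ is a limit of $u_{x,\rho}$ along a sequence $\rho\to0$. By Lemma 1 and (4), it is a $(0,0)$-minimizer, homogeneous of degree zero, with density $\Theta_u(x)$ at the origin. Let $\Theta_*=\int_{B_1}(2r)^{-p}$ be the density of a half-vortex.

**Lemma 2.** *(a) A non-constant homogeneous $(0,0)$-minimizer that is invariant along a line is a half-vortex.*

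*(b) An $(s,0)$-minimizer has a half-vortex among its tangent maps at all but countably many singular points.*

*(c) Let $U$ be a $(0,0)$-minimizer on $\mathbb R^3$ with $\sup_R\Theta_U(0,R)\le\Theta_*$ and uncountable singular set. Then $U$ is a translate of a half-vortex.*

*Proof.* (a) We extend the argument of [5, §4] to non-orientable maps. Write the map as $w(\theta)$, with $w\in W^{1,p}(\mathbb S^1;\mathcal N)$. Its density vanishes off the axis, so $w\in C^1$. The Euler–Lagrange equation says that $|w'|^{p-2}w'$ is parallel along $w$. Hence $w$ is a closed geodesic, and after a rotation its director is $n=(\cos\frac{j\theta}2,\sin\frac{j\theta}2,0)$ with $j\ge1$.

Consider the directors $\cos(t\psi)\,n+\sin(t\psi)\,e_3$, where $\psi(\theta+2\pi)=(-1)^j\psi(\theta)$ and $\psi$ has compact support off the axis. The second variation gives
$$\int r^{2-p}\Big(|\nabla\psi|^2-\frac{j^2}{4r^2}\psi^2\Big)\ge0 .$$
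Take $\psi=g(r)\zeta(z/R)$, multiplied by $\cos\frac\theta2$ if $j$ is odd, and let $R\to\infty$. If $j\ge2$, we obtain $\int r^{3-p}g'^2\,dr\ge\int r^{1-p}g^2\,dr$ for all $g\in C_c^\infty(0,\infty)$. But the best constant in this Hardy inequality is $(2-p)^2/4<1$. So $j=1$.

(b) The set $\{(x,\Theta_u(x)):x\in\operatorname{sing}u\}\subset\mathbb R^4$ has at most countably many isolated points. At any other point there are $x_k\to x$, $x_k\neq x$, with $\Theta_u(x_k)\to\Theta_u(x)$. Blowing up at the scales $|x_k-x|$, we find a tangent map $U$ and a unit vector $y$ with
$$\Theta_U(y)\ge\Theta_U(0)=\lim_{R\to\infty}\Theta_U(y,R).$$
By (4), $U$ is homogeneous about $y$ as well as about $0$. So it is invariant along $y$, and (a) applies.

(c) By (b), $U$ has a half-vortex as a tangent map at some point $x$. Then $\Theta_U(x,\cdot)\equiv\Theta_*$, so $U$ is homogeneous about $x$. ∎

We measure the distance to the half-vortices $V$ by
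$$\Delta_u(x,\rho)=s\rho+\varepsilon/\rho+\min_V\|u_{x,\rho}-V\|_{L^1(B_1)} .$$

**Lemma 3.** *For each small $\tau>0$ there is $\eta>0$ with the following property. Suppose that $s+\varepsilon+\|u-V\|_{L^1(B_1)}\le\eta$, where $V$ is a half-vortex with axis $\Gamma$. Then $|\Theta_u(0,\frac12)-\Theta_*|\le\tau$, and $u$ is $\tau$-close to $V$ in $C^1$ on $\{|y|\le1-\tau,\ \operatorname{dist}(y,\Gamma)\ge\tau\}$. If $\varepsilon=0$, every disc of radius $\tau$ orthogonal to $\Gamma$ and centred on $\Gamma\cap B_{1-2\tau}$ meets $\operatorname{sing}u$.*

*Proof.* The first two claims follow by compactness, from Lemma 1(b) and Proposition 1. The last holds because, for small $\eta$, $u$ is not contractible on the boundary of such a disc. ∎

The key point of this subsection is that closeness to a half-vortex persists down to the scale of the core.

**Proposition 2.** *For each $\eta>0$ there is $\delta>0$ with the following property. If $\Delta_u(0,1)\le\delta$, $\rho\ge\varepsilon$ and $x\in Z_\rho(u)\cap\overline B_{1/2}$, then*
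$$\Delta_u(x,t)\le\eta\quad\text{and}\quad|\Theta_u(x,t/2)-\Theta_*|\le\eta\qquad\text{for }\rho/\delta\le t\le1/4 .$$
*If $\varepsilon=0$ and $x\in\operatorname{sing}u\cap\overline B_{1/2}$, this holds for all $t\in(0,1/4]$, and $\Theta_u(x)\ge\Theta_*$.*

*Proof.* By Lemma 3, it suffices to prove the first inequality, and only for small $\eta$. Suppose that it fails with $\delta=1/k$ for some $u_k,x_k,\rho_k,t_k$. Along a subsequence, $u_k$ converges to a half-vortex and $x_k$ converges to a point of its axis. So $\Delta_{u_k}(x_k,\cdot)\to0$ locally uniformly on $(0,1/4]$. By continuity, we may increase $t_k$ so that $\Delta_{u_k}(x_k,t_k)=\eta$. Then $t_k\to0$ and $t_k\ge k\rho_k$.

A subsequence of $(u_k)_{x_k,t_k}$ converges to a $(0,0)$-minimizer $U$ on $\mathbb R^3$ with
$$0\in\operatorname{sing}U,\qquad\Delta_U(0,1)=\eta,\qquad\Theta_U(0,R)\le\lim_k\Theta_{u_k}(x_k,\tfrac14)=\Theta_* .$$
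Since $\eta$ is small, $\operatorname{sing}U$ is uncountable by Lemma 3. By Lemma 2(c), $U$ is a half-vortex. This contradicts $\Delta_U(0,1)=\eta$.

If $\varepsilon=0$ and $x$ is singular, we can take $\rho$ arbitrarily small. By Lemmas 3 and 2(b), $x$ is then a limit of points of density $\Theta_*$. Upper semicontinuity gives $\Theta_u(x)\ge\Theta_*$. ∎

Set $P_u(y,t)=\Theta_u(y,5t)-\Theta_u(y,2t)$. The following is a simple case of the approximation estimate of [16].

**Lemma 4.** *There are $\eta_0,C>0$ such that, if $\Delta_u(x,8t)\le\eta_0$, then some line $\Gamma$ through the origin satisfies*
$$\operatorname{dist}^2(y-y',\Gamma)\le Ct^2\big(P_u(y,t)+P_u(y',t)\big)\qquad\text{for all }y,y'\in B_t(x).$$

*Proof.* Scale to $x=0$, $t=1$, and consider the quadratic form $q(\xi)=\int_{B_4\setminus B_3}a_u|\xi\cdot\nabla u|^2$. By (4), $q(y-y')\le C(P_u(y,1)+P_u(y',1))$. By Lemma 3, $q(\xi)\ge c|\xi|^2$ on a plane, so the two largest eigenvalues of $q$ are at least $c$. Take for $\Gamma$ the remaining eigendirection. ∎

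### 3.4 A volume bound and the proof of the uniform estimates

This subsection is devoted to the following estimate.

**Proposition 3.** *There are $s_0,C>0$ such that $|Z_\rho(u)\cap B_1|\le C\rho^2$ whenever $u$ is an $(s,\varepsilon)$-minimizer on $B_4$, $s\le s_0$ and $\varepsilon\le\rho\le1$.*

We use the discrete Reifenberg theorem [16, Theorem 3.4] in the following form. Let the balls $B_h(x_i)\subset\mathbb R^3$ be disjoint, let $\mu=h\sum_i\delta_{x_i}$, and put
$$\beta^2(y,\tau)=\inf_{\text{lines }\Gamma}\tau^{-3}\int_{B_\tau(y)}\operatorname{dist}^2(\cdot,\Gamma)\,d\mu .$$
There are absolute constants $\delta_0>0$ and $C_0\ge1$ such that, for $R\ge h$, we have $\mu(B_R(x_0))\le C_0R$ provided that
$$\int_{B_t(x)}\int_0^t\beta^2(y,\tau)\frac{d\tau}\tau\,d\mu(y)\le\delta_0t\qquad\text{for all }B_t(x)\subset B_{2R}(x_0).\tag{8}$$

**Lemma 5.** *There are $\delta,C>0$ such that $|Z_\rho(u)\cap B_{1/2}|\le C\rho^2$ whenever $\Delta_u(0,1)\le\delta$ and $\varepsilon\le\rho\le1/2$.*

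*Proof.* Fix a small $\eta\le\eta_0$, take $\delta<1$ from Proposition 2, and put $h=\rho/\delta$. We may assume $h\le1/80$. Define $\mu$ using a maximal $2h$-separated subset $\{x_i\}$ of $Z_\rho(u)\cap B_{1/2}$.

For $y\in\operatorname{spt}\mu$, we have $\beta(y,\tau)=0$ if $\tau\le h$. Proposition 2 and monotonicity give
$$\int_h^{1/40}P_u(y,\tau)\frac{d\tau}\tau\le C\eta .$$
Apply Lemma 4 with $y'$ minimizing $P_u(\cdot,\tau)$ on $\operatorname{spt}\mu\cap B_\tau(y)$. This gives
$$\beta^2(y,\tau)\le\frac C\tau\int_{B_\tau(y)}P_u(\cdot,\tau)\,d\mu\qquad\text{for }h\le\tau\le\tfrac1{40}.$$

We show by induction on $R=2^jh\le1/80$ that $\mu(B_R(x))\le C_0R$ for all $x$. This is clear for $j=0$. If it holds for the smaller dyadic radii, a covering argument gives $\mu(B_\tau(y))\le CC_0\tau$ for $h\le\tau\le4R$. By Fubini's theorem, for $h\le t\le2R$ the left side of (8) is at most
$$C\int_h^t\int_{B_{2t}(x)}\frac{\mu(B_\tau(y))}{\tau}P_u(y,\tau)\,d\mu(y)\frac{d\tau}\tau\le CC_0^2\eta\,t .$$
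For small $\eta$, this closes the induction. So there are at most $C/h$ points $x_i$, and the lemma follows. ∎

*Proof of Proposition 3.* We claim that some integer $k$ has the following property. If $s\le1/k$ and $\varepsilon\le\rho\le1/k$, there are finitely many balls $B_{t_i}(x_i)$ with
$$x_i\in\overline B_1,\qquad t_i\ge\rho,\qquad\sum_it_i\le\frac12,\qquad\Big|Z_\rho(u)\cap B_1\setminus\bigcup_iB_{t_i}(x_i)\Big|\le k\rho^2 .$$

Otherwise, take counterexamples $u_k,\rho_k$, with $u_k\to U$ as in Lemma 1(b). We cover $\overline B_1$ as follows.

- Each regular point of $U$ has a neighbourhood that misses $Z_{\rho_k}(u_k)$ for large $k$.
- Each point where $U$ has a half-vortex as a tangent map has a neighbourhood in which $Z_{\rho_k}(u_k)$ has volume $O(\rho_k^2)$, by Lemma 5.
- The remaining points are countably many. We cover them by balls whose radii sum to at most $1/2$.

A finite subcover gives a contradiction for large $k$. This proves the claim.

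Let $s_0=1/k$. For $t>0$, let $m(t)<\infty$ be the supremum of $\rho^{-2}|Z_\rho(u)\cap B_1|$ over all $u,\rho$ as in the proposition with $\rho\ge t$. By scaling, $|Z_\rho(u)\cap B_{t_i}(x_i)|\le t_i\,m(t)\rho^2$. Hence $m(t)\le Ck^2+m(t)/2$, which bounds $m(t)$ independently of $t$. ∎

*Proof of the volume bound in Theorem 1(i), and of (iv).* Covering $K$ by small balls, we find $\rho_K>0$ such that
$$|Z_\rho(Q_L)\cap K|\le C_K\rho^2\qquad\text{for }0<\rho\le\rho_K,\quad 0\le L\le\rho_K^p .\tag{9}$$
For $\rho\ge L^{1/p}$, this is Proposition 3. It extends to smaller $\rho$ because $Z_\rho$ increases with $\rho$ and, by Proposition 1(b), misses $K$ when $\rho\le c_*L^{1/p}$.

If $x\notin Z_\rho(Q_L)$, Proposition 1(a) gives
$$\sup_{B_{\rho/8}(x)}e(Q_L)\le C\rho^{-p},\qquad\int_{B_{\rho/8}(x)}f_B(Q_L)\le CL^2\rho^{3-2p}.\tag{10}$$
For $L=0$, this shows that the $\rho/8$-neighbourhood of $S$ lies in $Z_\rho(Q_0)$, and the volume bound in (i) follows. For $L>0$, the first inequality in (10) and (9) give the weak-$L^2$ bound. The choice $\rho=c_*L^{1/p}$ gives the supremum bound. Since $\nabla Q_{L_k}\to\nabla Q_0$ almost everywhere, the convergence is strong in $L^q_{\rm loc}$ for $q<2$.

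By (10), the $\rho$-neighbourhood of $Z_{2\rho}$ lies in $Z_{C\rho}$ for a large fixed $C$. Applying (9) on a slightly larger compact set, we can therefore cover $K\cap Z_{2\rho}\setminus Z_\rho$, for small $\rho$, by $C_K/\rho$ balls of radius $\rho/8$ centred in this set. We sum (10) over these balls and over $\rho=2^jL^{1/p}$, up to a fixed small radius. Adding the contributions of $Z_{L^{1/p}}$ and of the rest of $K$, we get
$$\int_Kf_B(Q_L)\le C_K\Big(L^{2/p}+L^2\sum_{j\ge0}(2^jL^{1/p})^{2-2p}+L^2\Big)\le C_KL^{2/p},$$
because $p>1$. ∎

## 4 Regularity of the disclination lines

Throughout this section $\varepsilon=0$. We write $D_u(x,\rho)=\Theta_u(x,\rho)-\Theta_*$.

### 4.1 A decay estimate

**Proposition 4.** *Assume (H6), or else consider only $s=0$, in which case $s^\sigma$ is read as $0$. There is $N\ge2$ such that, if $0\in\operatorname{sing}u$ and $\Delta_u(0,8N)\le1/N$, then*
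$$D_u(0,1)\le\frac12\sup_{x\in\operatorname{sing}u\cap B_N}D_u(x,N)+Ns^\sigma .$$

*Proof.* Integrating the derivative of $t^{-p}\phi(t)$ and using (H6), we find
$$|\phi_s(t)-t^p|+|t\phi_s'(t)-pt^p|\le Cs^\sigma(1+t^p).\tag{11}$$

Suppose that $u_k$ is a counterexample with $N=k$. Write $S_k=\operatorname{sing}u_k$, $a_k=a_{u_k}$ and $T_k=T_{u_k}$. By Proposition 2, $D_{u_k}\ge0$ at the points of $S_k\cap B_k$ for large $k$. The same proposition shows that, up to rotations and a subsequence, $u_k\to V_0$ locally in $\mathbb R^3$. After a further small rotation, $S_k$ contains a point $t_ke_3$ with $t_k\to1$.

Put $E_k=D_{u_k}(0,1)^{1/2}$. Then $0<E_k\to0$ and $s_k^\sigma=o(E_k^2)$. By (4),
$$\int_{B_k(x)}a_k\frac{|(y-x)\cdot\nabla u_k|^2}{|y-x|^{5-p}}\,dy\le2E_k^2\qquad\text{for }x\in S_k\cap B_k .\tag{12}$$
We will show that $E_k^2=o(E_k^2)$. Each estimate below holds for large $k$, once the other parameters are fixed.

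*Step 1: estimates near the axis.* Using (12) at $0$ and at $t_ke_3$, we get
$$\int_{B_R}a_k\big(|\partial_zu_k|^2+|r\partial_ru_k|^2\big)\le C_RE_k^2 .\tag{13}$$
For $x=(x',x_3)$, we have the identity
$$r\partial_ru_k=(y-x)\cdot\nabla u_k+x'\cdot\nabla u_k-(z-x_3)\partial_zu_k .\tag{14}$$
If $x\in S_k\cap B_R$, it follows that $\int_{B_1}a_k|x'\cdot\nabla u_k|^2\le C_RE_k^2$. Since $u_k\to V_0$ in $C^1_{\rm loc}$ off the axis,
$$|x'|\le C_RE_k\qquad\text{for }x\in S_k\cap B_R .\tag{15}$$

For $\tau<1$, cover the tube $\mathcal T_\tau=\{r<\tau,\ |z|<R\}$ by $C_R/\tau$ balls $B_{3\tau}(x)$ with $x\in S_k$. On each ball, $\int a_k|\nabla u_k|^2\le C\tau^{3-p}$ by Lemma 1(a). By (12)–(15), on each ball we also have
$$\int a_k|r\partial_ru_k|^2\le C_R(\tau^{5-p}+\tau^{3-p}+\tau^2)E_k^2 .$$
Summing over the balls gives
$$\int_{\mathcal T_\tau}a_k|\nabla u_k|^2\le C_R\tau^{2-p},\qquad\int_{\mathcal T_\tau}a_k|r\partial_ru_k|^2\le C_R\tau^{2-p}E_k^2 .\tag{16}$$

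*Step 2: linearization.* On compact sets off the axis, write the director of $u_k$ as
$$\big(\cos\psi_k\cos(\tfrac\theta2+v_k),\ \cos\psi_k\sin(\tfrac\theta2+v_k),\ \sin\psi_k\big).$$
Here $v_k$ is periodic and $\psi_k$ is antiperiodic under $\theta\mapsto\theta+2\pi$, and $\mathbf v_k=(v_k,\psi_k)\to0$ in $C^1_{\rm loc}$.

Infinitesimal rotations of the director produce the fields $(1,0)$, $(0,\cos\frac\theta2)$ and $(0,\sin\frac\theta2)$. By the inverse function theorem, after a small rotation of the director, $\mathbf v_k$ is orthogonal to these three fields in $L^2(A)$, where $A=\{1<r<2,\ |z|<1\}$.

We have $|\nabla u_k|^2=|\nabla\psi_k|^2+\cos^2\psi_k\,|\nabla v_k+e_\theta/(2r)|^2$. The linearized Euler–Lagrange equations are therefore
$$\operatorname{div}\Big(r^{2-p}\Big[\nabla v+(p-2)\frac{\partial_\theta v}re_\theta\Big]\Big)=0,\qquad\operatorname{div}(r^{2-p}\nabla\psi)+\tfrac14r^{-p}\psi=0 .\tag{17}$$
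They are elliptic because $p>1$. By (11), $\mathbf v_k$ solves (17) up to terms $\operatorname{div}f_k+g_k$ with, locally,
$$|f_k|+|g_k|\le C\big(|\mathbf v_k|^2+|\nabla\mathbf v_k|^2+s_k^\sigma\big).$$
Let $G\Subset G'$ be sets of the form $\{r_1<r<r_2,\ |z|<R\}$, $r_1>0$, that contain $A$. Since $\mathbf v_k\to0$ in $C^1(G')$, Caccioppoli's inequality gives
$$\|\nabla\mathbf v_k\|_{L^2(G)}\le C\|\mathbf v_k\|_{L^2(G')}+o(E_k).\tag{18}$$
Poincaré's inequality in the variables $(r,z)$ and (13) give $\|\mathbf v_k\|_{L^2(G')}\le C(\|\mathbf v_k\|_{L^2(A)}+E_k)$.

Suppose that $\|\mathbf v_k\|_{L^2(A)}/E_k$ is unbounded. Then a subsequence of $\mathbf v_k/\|\mathbf v_k\|_{L^2(A)}$ converges to a non-zero solution of (17) that depends on $\theta$ only. Such a solution is a combination of the three fields above, contrary to orthogonality.

Hence, along a subsequence, $\mathbf v_k/E_k$ converges weakly in $H^1_{\rm loc}(\{r>0\})$ to a smooth solution $(v,\psi)$ of (17).

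For $t\in\mathbb R$, put $\mathcal D_t=r\partial_r+(z-t)\partial_z$ and $d_t=|y-te_3|$. Choose $x_k\in S_k$ with $x_k\to te_3$. By (15), a subsequence of $x_k'/E_k$ has a limit $b(t)$. We can take $b(0)=b(1)=0$. Lower semicontinuity in (12) gives
$$\int_{\mathbb R^3}r^{2-p}d_t^{\,p-5}\Big(\Big|\mathcal D_tv-\frac{b(t)\cdot e_\theta}{2r}\Big|^2+|\mathcal D_t\psi|^2\Big)dy\le C,\tag{19}$$
with $C$ independent of $t$.

In the next two steps we prove that $v=\psi=0$. Double integrals are taken with respect to $dr\,dz$, and $G_R(t)=(0,R)\times(t-R,t+R)$. We denote by $\varrho\,*$ convolution in $z$ with an arbitrary mollifier supported in $(-1,1)$.

*Step 3: modes that do not move the line.* Let $w(r,z)$ be a real Fourier coefficient, in $\theta$, either of $v$ with integer frequency $m\ge0$, $m\ne1$, or of $\psi$ with half-integer frequency $m$. In the half-plane $\{r>0\}$,
$$\operatorname{div}(r^{3-p}\nabla w)=\lambda r^{1-p}w,\qquad\iint r^{3-p}d_t^{\,p-5}|\mathcal D_tw|^2\le C,\tag{20}$$
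where $\lambda=(p-1)m^2$ or $\lambda=m^2-\frac14$, respectively. In both cases $\lambda\ge0$. Since $\mathcal D_t-\mathcal D_{t+R}=R\partial_z$,
$$\iint_{G_R(t)}r^{3-p}\big(R^2|\partial_zw|^2+|r\partial_rw|^2\big)\le CR^{5-p}\qquad\text{for all }R>0,\ t\in\mathbb R.\tag{21}$$
Using (21) on rectangles of size $2\tau$ and summing, we get $\int_{-R}^R\int_\tau^{2\tau}|\partial_rw|^2\le C_R/\tau$. A dyadic sum then gives $\|w(r,\cdot)\|_{L^2(-R,R)}\le C_R|\log r|$ for $r<1/2$.

The function $W=\varrho*\partial_zw$ solves the equation in (20). For $R\ge1$, it satisfies
$$|W|\le C_R|\log r|\quad(r<\tfrac12,\ |z|<R),\qquad\iint_{G_R(0)}r^{3-p}W^2\le CR^{3-p}.$$
Apply Caccioppoli's inequality with a cut-off that vanishes for $r<\tau$ and outside $G_{2R}(0)$. We obtain
$$\iint_{G_R(0)\cap\{r>2\tau\}}r^{3-p}|\nabla W|^2\le C_R\tau^{2-p}\log^2\tau+CR^{1-p}.$$
Letting $\tau\to0$ and then $R\to\infty$, we see that $W$ is constant. Its growth bound forces $W=0$.

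So $w$ depends on $r$ only, and by the equation it is a combination of two distinct real powers of $r$. The integral bound in (20) becomes $\int_0^\infty|rw'|^2\,dr/r<\infty$, so $w$ is constant. If $\lambda>0$, the equation gives $w=0$. If $\lambda=0$, the orthogonality in Step 2 gives $w=0$.

*Step 4: the mode that moves the line.* Fix a horizontal unit vector $\mathbf e$, and put
$$h(r,z)=r\int_0^{2\pi}v\;\mathbf e\cdot e_\theta\,d\theta .$$
By (19), with $c(t)=\frac\pi2b(t)\cdot\mathbf e$,
$$\iint r^{1-p}d_t^{\,p-5}|\mathcal D_th-h-c(t)|^2\le C .\tag{22}$$
Comparing $t=0$ and $t=R$, we find constants $c_R$ such that
$$\iint_{G_R(0)}r^{1-p}|\partial_zh-c_R|^2\le CR^{3-p}.\tag{23}$$

Now use (3) with $X=\chi(r)\zeta(z)\mathbf e$, where $\chi,\zeta$ are smooth with bounded support and $\chi=1$ near $r=0$:
$$\int\chi'\zeta\,T_k(\mathbf e,e_r)+\chi\zeta'\,T_k(\mathbf e,e_3)=0 .$$
Up to errors that are $O(E_k^2)$ in $L^1_{\rm loc}(\{r>0\})$,
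$$T_k(\mathbf e,e_r)=(2r)^{-p}\,\mathbf e\cdot e_r+p(2r)^{1-p}\Big(\frac{\partial_\theta v_k}r\,\mathbf e\cdot e_r-\partial_rv_k\;\mathbf e\cdot e_\theta\Big),$$
$$T_k(\mathbf e,e_3)=-p(2r)^{1-p}\,\partial_zv_k\;\mathbf e\cdot e_\theta .$$
The term $(2r)^{-p}\mathbf e\cdot e_r$ has zero mean in $\theta$. Since $|T_k(\mathbf e,e_3)|\le a_k|\nabla u_k||\partial_zu_k|$, a thin tube $\mathcal T_\tau$ contributes at most $C\tau^{1-p/2}E_k$, by (13) and (16).

Divide by $E_k$, let $k\to\infty$, and then let $\tau\to0$. After an integration by parts in $\theta$, we obtain
$$\iint r^{1-p}\big(\chi'\zeta\,\partial_rh+\chi\zeta'\,\partial_zh\big)=0 .$$
Letting $\chi$ tend to an indicator function, we deduce
$$r^{1-p}\int\zeta\,\partial_rh(r,z)\,dz=\int_0^r\tau^{1-p}\int\zeta'\,\partial_zh(\tau,z)\,dz\,d\tau .\tag{24}$$

Therefore $W=\varrho*\partial_zh$ solves $\operatorname{div}(r^{1-p}\nabla W)=0$. By (23), (24) and the Cauchy–Schwarz inequality, $|r^{1-p}\partial_rW|\le C_Rr^{1-p/2}$ on $G_R(0)$. So $W$ is locally bounded up to $r=0$, and its flux vanishes there. Caccioppoli's inequality thus holds without a boundary term, and (23) gives
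$$\iint_{G_R(0)}r^{1-p}|\nabla W|^2\le\frac C{R^2}\iint_{G_{2R}(0)}r^{1-p}|W-c_{3R}|^2\le CR^{1-p}\qquad(R\ge1).$$
Hence $\partial_zh$ is constant, and (24) gives $\partial_rh=0$.

Write $h=h_0+h_1z$, so that $\mathcal D_th-h=-h_0-h_1t$. The weight in (22) is not integrable near $(0,t)$, and $c(0)=c(1)=0$. It follows that $h=0$.

We have shown that $v=\psi=0$. By Rellich's theorem and (18),
$$\mathbf v_k/E_k\to0\quad\text{strongly in }H^1_{\rm loc}(\{r>0\}).\tag{25}$$

*Step 5: return to the energy.* Put $m_k=|\nabla u_k|^p-(2r)^{-p}$. Fix a smooth non-increasing function $\omega$ with $\omega=1$ on $[0,1]$ and $\omega=0$ on $[4,\infty)$. Let $\zeta(z)=\omega(z^2)$, and let $\chi(r)\ge0$ be a cut-off equal to $1$ on $[0,2]$.

Use (3) with $X=\chi\zeta\,re_r$. We apply (11) and subtract the identity $\int((2-p)\chi+r\chi')\zeta\,(2r)^{-p}=0$. This gives
$$\int\chi\zeta\big((2-p)m_k+a_k|\partial_zu_k|^2\big)=\int r\chi'\zeta\big(a_k|\partial_ru_k|^2-m_k\big)+\int\chi\zeta'a_k\,r\partial_ru_k\cdot\partial_zu_k+o(E_k^2).$$

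The part of $m_k$ that is linear in $\mathbf v_k$ is $2p(2r)^{-p}\partial_\theta v_k$, which has zero mean in $\theta$. By (25), the first integral on the right is therefore $o(E_k^2)$. The second is $o(E_k^2)$ outside $\mathcal T_\tau$ by (25), and at most $C\tau^{1-p/2}E_k^2$ inside by (13) and (16). Since $\tau$ is arbitrary,
$$\int\chi\zeta\,m_k\le o(E_k^2).\tag{26}$$

The weight $\Xi=\chi\zeta-\omega(|y|^2)$ has compact support and satisfies $0\le\Xi\le Cr^2$. Consider a circle $\{r,z\text{ constant}\}$ in this support with $r>CE_k$. By (15), $u_k$ is not contractible on it. Its image thus has length at least $\pi$, and Jensen's inequality gives $\int_0^{2\pi}m_k\,d\theta\ge0$. Consequently,
$$\int\Xi\,m_k\ge-C\int_0^{CE_k}r^{3-p}\,dr\ge-CE_k^{4-p}.\tag{27}$$

Finally, $\int_{B_\rho}(e(u_k)-(2r)^{-p})=\rho^{3-p}D_{u_k}(0,\rho)\ge E_k^2$ for $1\le\rho\le2$. We average in $\rho$ and use (11), (26) and (27):
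$$E_k^2\le\int\omega(|y|^2)\,m_k+o(E_k^2)\le o(E_k^2)+CE_k^{4-p}.$$
This is impossible, because $4-p>2$. ∎

**Corollary 1.** *There is $\delta_1>0$ such that, if $\Delta_u(0,1)\le\delta_1$, every tangent map at every $x\in\operatorname{sing}u\cap B_{1/4}$ is a half-vortex. If (H6) holds or $s=0$, there are also $C,\gamma>0$ such that*
$$0\le D_u(x,\rho)\le C\rho^{2\gamma}\qquad\text{for these }x\text{ and }\rho\le1/32 .\tag{28}$$

*Proof.* Assume first (H6) or $s=0$. Let $F(\rho)$ be the supremum of $D_u(x,\rho)$ over singular points with $|x|\le\frac14+2\rho$. For small $\delta_1$, Proposition 2 allows us to apply Proposition 4 to $u_{x,\rho}$. We get
$$F(\rho)\le\tfrac12F(N\rho)+N\rho^\sigma\qquad\text{for }N\rho\le1/32,$$
and iteration proves (28).

In general, let $U$ be a tangent map at $x$. By Proposition 2, $\Delta_U(0,1)$ is as small as we wish if $\delta_1$ is small. The case $s=0$ of (28) gives $\Theta_U(0)=\Theta_*$. By Lemmas 3 and 2(c), $U$ is a half-vortex. ∎

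In particular, a point is a disclination point as soon as one of its tangent maps is a half-vortex.

### 4.2 Conclusion of the proof of Theorem 1

We use Reifenberg's theorem in the form given in [7, Theorem 1.1]. Let $E\ni0$ be a closed subset of $\mathbb R^3$. Suppose that for all $x\in E\cap B_{10}$ and $t\le10$ there is a line $\Gamma_{x,t}\ni x$ such that, inside $B_t(x)$, each of $E$ and $\Gamma_{x,t}$ lies within $\eta t$ of the other. If $\eta$ is small, there is a homeomorphism $g$ of $\mathbb R^3$ with $|g-\mathrm{id}|<1/10$ and $E\cap B_1=g(\Gamma_{0,10})\cap B_1$.

**Lemma 6.** *There is $\delta_2\le\delta_1$ with the following property. Suppose that $0\in\operatorname{sing}u$ and $s+\|u-V\|_{L^1(B_1)}\le\delta_2$, where $V$ is a half-vortex with axis $\mathbb R\mathbf e$, $|\mathbf e|=1$. Then there is an arc $J$, with endpoints within $10^{-3}$ of $\pm\mathbf e/200$, such that*
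$$\operatorname{sing}u\cap B_{1/400}\subset J\subset\operatorname{sing}u\cap B_{1/100}.$$

*Proof.* By Proposition 2 and Lemma 3, Reifenberg's theorem applies to $\operatorname{sing}u$ at scale $1/100$, with initial line $\mathbb R\mathbf e$. Take $J=g(\mathbb R\mathbf e\cap\overline B_{1/200})$. ∎

*Proof of (i).* Write $u=Q_0$. If $d=2$, tangent maps are invariant along $e_3$, so $\Sigma=\emptyset$ by Lemma 2(a).

Let $d=3$. By Corollary 1 and Lemma 6, $S\setminus\Sigma$ is open in $S$ and is a one-dimensional manifold. Fix a point of $S$, say the origin, and a tangent map $U$ there.

At a singular point $y\ne0$ of $U$, all tangent maps are invariant along $y$. They are therefore half-vortices with axis $\mathbb Ry$. By Lemma 6, the cone $\operatorname{sing}U\setminus\{0\}$ consists of a finite number $m$ of rays. On $\mathbb S^2$, the map $U$ is continuous except at $m$ points, around each of which it is not contractible. Since $\pi_1(\mathcal N)=\mathbb Z_2$, the number $m$ is even.

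We claim that there are $R,\tau>0$ such that, for each $y\in S$ with $0<|y|\le R$, Lemma 6 applies to $u_{y,t}$ with $\mathbf e=y/|y|$, for some $t\in[\tau|y|,|y|/2]$. Otherwise, take counterexamples $y_k$ for $R=\tau=1/k$, and blow up at the scales $|y_k|$. The limit of $y_k/|y_k|$ is a singular point of a tangent map, and the previous paragraph gives a contradiction.

In particular, $B_R\setminus\{0\}$ contains no point of $\Sigma$. As $S$ is relatively closed, $\Sigma$ is locally finite in $\Omega$.

By the claim, each such $y$ is joined in $S\cap B_{|y|/200}(y)$ to points $y^\pm$ with $\pm(|y^\pm|-|y|)\ge\tau|y|/400$. Call a component of $S\cap B_R\setminus\{0\}$ a *branch* if it meets $B_{R/2}$. By iterating the last observation, we see that each branch contains a path tending to $0$ and a path tending to a point of $\partial B_R$. Being a connected one-dimensional manifold, it is an open arc with these two ends. Each branch has length at least $R$, so there are finitely many by the volume bound.

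It remains to check parity. Let $u_{0,\rho_k}\to U$, and apply Lemma 6 near the $m$ singular points of $U$ on $\mathbb S^2$. For large $k$, the set $S\cap\partial B_{\rho_k}$ lies in $m$ disjoint subarcs of $S$, each with one endpoint inside $B_{\rho_k}$ and one outside its closure. Every branch runs from inside to outside, so it contains an odd number of these subarcs. Hence the number of branches has the parity of $m$, which is even. ∎

*Proof of (ii).* Let $y_k\to x\in S$ with $y_k\notin S$. Let $x_k\in S$ be nearest to $y_k$, and put $\rho_k=|y_k-x_k|$. If $\Delta_u(x_k,4\rho_k)\to0$, Lemma 3 gives $\rho_k|\nabla u(y_k)|\to1/2$. In the original norm, this limit is $s_+/\sqrt2$. By Proposition 2, this case occurs whenever $x$ is a disclination point.

For general $x$, blow up at $x$ at the scales $|y_k-x|$. Along a subsequence we obtain a tangent map $U$, and the points $y_k$ converge, after rescaling, to a unit vector $y$. If $y$ is regular for $U$, then $|\nabla u(y_k)|\le C/|y_k-x|\le C/\rho_k$. Otherwise $y$ is a disclination point of $U$. Then $\rho_k=o(|y_k-x|)$ by Lemma 3, and Proposition 2 again gives $\Delta_u(x_k,4\rho_k)\to0$. ∎

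*Proof of (iii).* We work near a disclination point. By (28) and Lemma 4, for $x\in S$ and small $\rho$, the set $S\cap B_\rho(x)$ lies within $C\rho^{1+\gamma}$ of a line through $x$. By Proposition 2 and Lemma 3, it contains a point at distance between $\rho/4$ and $\rho/2$ from $x$. So the lines at the scales $\rho$ and $\rho/2$ form an angle $O(\rho^\gamma)$.

These lines therefore converge to a line $\Gamma_x$, and $\operatorname{dist}(y,\Gamma_x)\le C|y-x|^{1+\gamma}$ for nearby $y\in S$. Exchanging $x$ and $y$, we see that $\Gamma_x$ and $\Gamma_y$ form an angle $O(|x-y|^\gamma)$. Thus the arc $S$ is locally the graph of a $C^{1,\gamma}$ function.

Now let $w=u_{x,\rho}$, with $\rho$ small. By (ii), $|\nabla w|\ge c$ on $B_1$, so $a_w^{-1}\le C|\nabla w|$ there. By (4), (28) and Lemma 1(a),
$$\Big\|\rho\frac{d}{d\rho}u_{x,\rho}\Big\|_{L^1(B_1)}\le\Big(\int_{B_1}a_w|y\cdot\nabla w|^2\Big)^{1/2}\Big(\int_{B_1}a_w^{-1}\Big)^{1/2}\le C\rho^\gamma .$$
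Integration in $\rho$ gives the uniqueness of the tangent map, with the stated rate. ∎

*Proof of (v).* By Lemma 3, the interior of $K$ contains a small solid cylinder around the disclination point, whose lateral boundary misses $S$, such that $Q_0$ is not contractible on the boundary of any cross-section. Each cross-section thus contains a point $x\in S$. By (ii), $|\nabla Q_0(y)|\ge c/|y-x|$ at its regular points. Hence $\nabla Q_0\notin L^2(K)$.

The maps $Q_{L_k}$ converge uniformly on the lateral boundary. For large $k$, each cross-section therefore contains a point where $\operatorname{dist}(Q_{L_k},\mathcal N)\ge c$, since otherwise $\Pi\circ Q_{L_k}$ would contract the boundary loop. With $\Lambda_k=\sup_K|\nabla Q_{L_k}|\to\infty$, it follows that
$$\int_Kf_B(Q_{L_k})\ge c\Lambda_k^{-2}.$$
Combined with the upper bounds in (iv), this gives $\Lambda_k\ge cL_k^{-1/p}$ and $\int_Kf_B(Q_{L_k})\ge cL_k^{2/p}$. ∎
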